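# Counterexamples to the Liouville, recurrence and area growth conjectures for properly embedded minimal surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct properly embedded minimal surfaces in $\mathbb R^3$, with any prescribed number $q\in\{2,3,\dots,\infty\}$ of ends, that are transient and carry nonconstant positive harmonic functions. This disproves the Liouville conjecture of Meeks and Sullivan and Meeks's multiple-end recurrency conjecture. We also construct transient properly embedded minimal surfaces outside a double cone with arbitrarily fast area growth. This disproves Meeks's quadratic area growth conjecture and answers a question of Colding, Martín and Minicozzi. The tool is a desingularization theorem that allows a varying intersection angle and can be iterated infinitely often.

## 1. Introduction

Let $M\subset\mathbb R^3$ be a connected, properly embedded minimal surface, and let $(r,\varphi,x_3)$ be cylindrical coordinates. We consider three conjectures from [M, MP, MPR].

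1. **Liouville conjecture** (Meeks, Sullivan). Every positive harmonic function on $M$ is constant.
2. **Multiple-end recurrency conjecture** (Meeks). If $M$ has more than one end, Brownian motion on $M$ is recurrent.
3. **Quadratic area growth conjecture** (Meeks). $M$ has quadratic area growth if and only if some double cone meets $M$ in a compact set.

**Previous results.** Collin, Kusner, Meeks and Rosenberg [CKMR] proved that $M$ is recurrent if it has two limit ends. They also proved parabolicity and quadratic area growth for ends lying between two catenoids. Meeks, Pérez and Ros [MPR] proved Conjecture 1 for doubly and triply periodic surfaces. Neel [N1] excluded nonconstant bounded harmonic functions when $M$ has bounded curvature.

In [N2], Neel proved parabolicity and quadratic area growth in regions within logarithmic factors of the exterior of a cone. Colding and Minicozzi [CM1] proved Euclidean volume growth under a sublinear height bound in every dimension. In [CM2] they showed that sums of catenoids give stationary *varifolds* outside a cone with arbitrarily fast growth. Colding, Martín and Minicozzi constructed a properly *immersed* minimal surface in $\mathbb R^3$ with exponential area growth and asked for an embedded one [CMM, Question 3.1].

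We show that all three conjectures are false.

**Theorem A.** *For every $q\in\{2,3,\dots,\infty\}$ there is a connected, properly embedded minimal surface in $\mathbb R^3$ with $q$ ends that is transient and carries a nonconstant positive harmonic function. All its ends but one are catenoidal.*

For $q=\infty$ there is exactly one limit end. So the recurrence theorem of [CKMR] does not extend from two limit ends to one.

**Theorem B.** *For every increasing function $\Psi$ there is a connected, one-ended, transient, properly embedded minimal surface $M\subset\{|x_3|\le\frac23r\}$ with $\operatorname{Area}(M\cap B_R)\ge\Psi(R)$ for all large $R$.*

In particular, neither the parabolicity theorem nor the area theorem of [N2] extends to the exterior of every cone, even for embedded surfaces. We do not settle the Liouville problem for bounded functions or for one-ended surfaces. Nor do we treat regions $\{|x_3|\le\delta r\}$ with $\delta$ small.

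**Method.** We desingularize infinitely many coaxial catenoids, one intersection curve at a time. Traizet [T] suggested such an induction heuristically, and the use of many nearly coincident catenoids parallels [CM2].

Kapouleas [K1] desingularized finite families of coaxial catenoids using rotational symmetry of high order. That order depends on the family, so the theorem cannot be iterated. He has also announced a general theorem without symmetry and outlined its proof [K2]. We do not use these results. We prove the theorem we need by a different method, based on the Weierstrass representation, including the nondegeneracy required to iterate it.

## 2. The desingularization theorem

Let $R$ be the reflection $x_2\mapsto-x_2$, let $Q$ be the rotation by $\pi$ about the $x_3$-axis, and let $G=\langle R,Q\rangle$. Put $\rho=\log r$.

A **$G$-surface** is a proper $G$-equivariant minimal immersion $X:M\to\mathbb R^3$, possibly disconnected or nonorientable, which outside a compact set consists of finitely many $G$-invariant graphs
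$$x_3=g(\rho,\varphi),\qquad g\in\operatorname{span}\{1,\rho\}+e^{-\rho}H^4 .$$
Here $H^4$ is the Sobolev space of a half-cylinder. We call these ends *catenoidal*. The coefficient of $\rho$ is the *growth* of the end.

Choose an equivariant line field $\Lambda$, transverse to $M$ and vertical outside a compact set. Define two Hilbert spaces of equivariant sections of $\Lambda$:

- $\mathcal X$: locally $H^4$, and in $\operatorname{span}\{1,\rho\}+e^{-\rho}H^4$ on each end;
- $\mathcal Y$: locally $H^2$, and in $e^{-\rho}H^2$ on each end.

Let $\mathbf H(Y)$ be $1+r^2$ times the projection to $\Lambda$ of the mean curvature vector of $X+Y$. For a graph this is $g_{\rho\rho}+g_{\varphi\varphi}$ plus quasilinear terms carrying a factor $e^{-2\rho}$. Hence $\mathbf H:\mathcal X\to\mathcal Y$ is smooth near $0$.

Its derivative $L$ is a weighted Jacobi operator applied to the normal part of $Y$. Call $M$ **nondegenerate** if $L$ is onto. This does not depend on $\Lambda$.

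**Lemma 1.** *A catenoid about the $x_3$-axis is nondegenerate.*

*Proof.* In conformal coordinates we must solve $\psi_{ss}+\psi_{\varphi\varphi}+2\operatorname{sech}^2s\,\psi=f$ for $f\in e^{-|s|}H^2$. Only the modes $\cos2j\varphi$ occur.

For $j=0$, the homogeneous solutions are $\tanh s$ and $1-s\tanh s$. Variation of parameters gives a solution of at most linear growth. The equation then gives $\psi''\in e^{-|s|}H^2$, so $\psi\in\mathcal X$.

On the other modes put $\psi=\chi/\cosh s$. The conjugated operator has quadratic form $\int|\nabla\chi|^2-(\tanh^2s+2\operatorname{sech}^2s)\chi^2$. This is coercive because $\int\chi_\varphi^2\ge4\int\chi^2$. Apply Lax–Milgram and elliptic regularity. ∎

A **seam** is a $G$-invariant closed curve, disjoint from the axis, such that:

- it meets each meridian half-plane once, transversally;
- near it, $X$ consists of two $G$-invariant embedded annuli crossing transversally along it.

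A **configuration** is a nondegenerate $G$-surface whose ends have distinct nonzero growths and whose multiple points form finitely many disjoint seams. Since the growths are distinct, the intersection pattern is stable under equivariant perturbations that are $C^1$-small on a large compact set and change each $g_\rho$ uniformly little.

Write $\mathcal E(F)=\int|\nabla F|^2$.

**Theorem C.** *Let $\gamma$ be a seam of a configuration $M$. For every large odd $m$ there is a configuration $M^m$ with the following properties.*

1. *Two annuli around $\gamma$ are replaced by a connected embedded surface of genus $2m-1$ with four boundary curves, and the rest of $M$ is perturbed. Components not meeting $\gamma$ are unchanged. The seams of $M^m$ are perturbations of the other seams of $M$.*
2. *As $m\to\infty$, $M^m\to M$ locally in the Hausdorff sense, and smoothly away from $\gamma$. The graph functions of the ends converge in $\operatorname{span}\{1,\rho\}+e^{-\rho}H^4$.*
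3. *If functions $F_m$ on $M^m$ are uniformly bounded and have bounded energy, a subsequence converges weakly in $H^1_{\rm loc}$ away from $\gamma$ to a function whose four traces on $\gamma$ agree.*

## 3. Proof of Theorem C

Put $\varepsilon=1/m$. Constants $K$, and those in $O(\cdot)$, do not depend on $m$. Dot products are complex bilinear. The symbol $\delta$ denotes linearization at the unperturbed data.

### 3.1. Coordinates and unknowns

Let $A,B$ be the annuli through the analytic curve $\gamma$. Choose unit conormals to $\gamma$ in $A$ and $B$, making an angle $2\theta\in(0,\pi)$. Set $\alpha=\cos\theta$ and $\beta=\sin\theta$.

Parametrize $\gamma$ by $s\in\mathbb R/2\pi\mathbb Z$, starting on the mirror of $R$, with speed $\ell$ chosen so that
$$E=-\ell^2(\alpha^2\log\alpha^2+\beta^2\log\beta^2)\quad\text{is constant.}\tag{1}$$
This condition determines the spacing of the handles.

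Take an orthonormal frame with $\gamma'=\ell\mathbf e_3$ in which the two conormals are $\alpha\mathbf e_1\pm\beta\mathbf e_2$. The corresponding normals are $n_A=-\beta\mathbf e_1+\alpha\mathbf e_2$ and $n_B=\beta\mathbf e_1+\alpha\mathbf e_2$.

Let $D_\sigma=\{w=s+iy\in\mathbb C/2\pi\mathbb Z:|y|\le\sigma\}$. We fix a small $\sigma>0$, independent of $m$. All the above data extend holomorphically to a neighbourhood of $D_{2\sigma}$, with $|\alpha|,|\beta|<1$ there.

Let $\mathcal H^p$ be the space of series $\sum f_ne^{inw}$ with norm
$$\|f\|_p^2=\sum|f_n|^2e^{2\sigma|n|}(1+|n|)^{2p}.$$
It is a Banach algebra for $p>\frac12$, and it embeds compactly in $\mathcal H^{p'}$ for $p'<p$. The space $\mathcal H^{7/2}$ consists of the holomorphic functions in $H^4(D_\sigma)$.

Let $\mathcal Z$ be the real Hilbert space of $\pi$-periodic $z=(\lambda,\vartheta,\omega,\omega_1,\omega_2)\in(\mathcal H^{5/2})^5$ in which $\lambda,\vartheta,\omega$ have real Fourier coefficients and $\omega_1,\omega_2$ have imaginary ones. Define a skew matrix $\Omega$ by
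$$\Omega\mathbf e_1=\omega\mathbf e_2+\omega_1\mathbf e_3,\qquad\Omega\mathbf e_2=-\omega\mathbf e_1+\omega_2\mathbf e_3 .$$
For small $z$ set
$$u=\ell\cos(\theta+\vartheta)\,e^{\lambda+\Omega}\mathbf e_1,\qquad v=\ell\sin(\theta+\vartheta)\,e^{\lambda+\Omega}\mathbf e_2,\qquad c=\ell\,e^{\lambda+\Omega}\mathbf e_3,$$
$$a=u+v,\qquad b=u-v,\qquad k=\cos^2(\theta+\vartheta).$$
Pointwise, $z$ is a coordinate on the five-dimensional manifold
$$c\cdot a=c\cdot b=0,\qquad a\cdot a=b\cdot b=c\cdot c.\tag{2}$$
Each $x\in\{u,v,ic\}$ has the symmetries
$$x(w+\pi)=Qx(w),\qquad x(-\bar w)=R\,\overline{x(w)}.\tag{3}$$

At $z=0$, Björling's formula gives conformal parametrizations
$$A(w)=\gamma(0)+\operatorname{Re}\int_0^w(c-ia)\,dw,\qquad B(w)=\gamma(0)+\operatorname{Re}\int_0^w(c-ib)\,dw .$$
For small $\sigma$ these embed $D_{2\sigma}$, and their images contain no multiple points of $X$ outside $\gamma$.

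### 3.2. A modulated Scherk tower

Define
$$\Sigma=\{(w,\zeta):w\in D_\sigma,\ \zeta^2=k(w)-\sin^2mw\},\qquad\nu=\frac{u\cos mw-iv\sin mw}{\zeta}.$$
For small $z$ and large $m$, Rouché's theorem shows that there are $4m$ simple branch points, all in $|y|<\varepsilon$. So $\Sigma$ is connected, has four boundary curves, and has genus $2m-1$.

We have $\nu\cdot c=0$ and $\nu\cdot\nu=c\cdot c$. Thus $(c-i\nu)\,dw$ is a holomorphic null form on $\Sigma$. It has no zeros, including at the branch points. Hence
$$\operatorname{Re}\int c\,dw+\operatorname{Im}\int\nu\,dw\tag{4}$$
is a possibly multivalued minimal immersion. We start the second integral at a branch point.

For constant real data with $\ell=1$, in the variable $t=mw$ and after dilation by $m$, its frame components are
$$X_1=\alpha\log\Big|\frac{\zeta-i\sin t}{\alpha}\Big|,\qquad X_2=\beta\log\Big|\frac{\zeta+\cos t}{\beta}\Big|,\qquad X_3=\operatorname{Re}t.\tag{5}$$
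This is Scherk's singly periodic surface, and the parametrization is injective. Indeed, $\alpha^2\cosh(2X_1/\alpha)=|\zeta|^2+|\sin t|^2$ increases strictly with $|\operatorname{Im}t|$, so $X$ determines $t$ up to conjugation. The maps $(t,\zeta)\mapsto(\bar t,\pm\bar\zeta)$ change the signs of $X_1$ and $X_2$ respectively, and fix the respective zero sets pointwise.

We now compute the periods of (4). Note that $|\sin t|\ge1$ on $|t|=\pi/2$. Put
$$J(w,t)=\big(u(w)\cot t-iv(w)\big)\Big(1-\frac{k(w)}{\sin^2t}\Big)^{-1/2},\qquad U(w)=\frac1{2\pi i}\oint_{|t|=\pi/2}J(w+\varepsilon t,t)\,dt.$$
Define $V$ in the same way, with $(v,u,1-k)$ in place of $(u,v,k)$.

The periods of $\nu\,dw$ around consecutive pairs of branch points are $\pm2\pi\varepsilon U$ evaluated at the *nodes* $\pi\varepsilon\mathbb Z$, and $\pm2\pi\varepsilon V$ evaluated at the *half-nodes* $\pi\varepsilon(\mathbb Z+\frac12)$. The strip retracts onto a closed curve through the branch points, and $\operatorname{Re}\oint c\,dw=0$ by (3). Therefore (4) is single-valued provided that
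$$U\text{ is real at the nodes and }V\text{ is real at the half-nodes.}\tag{6}$$
In that case, after a horizontal translation, it is equivariant for the action $(w,\zeta)\mapsto(-\bar w,\bar\zeta)$, $(w+\pi,-\zeta)$ of $G$.

For real data with $k=\alpha^2$, collapsing the contour gives
$$\frac1{2\pi i}\oint e^{i\xi t}J(w,t)\,dt=Cu+Sv,\tag{7}$$
where, with $t_0=\arcsin\alpha$,
$$C=\frac1\pi\int_{-t_0}^{t_0}\frac{\cos\xi t\,\cos t}{\sqrt{\alpha^2-\sin^2t}}\,dt,\qquad S=\frac1\pi\int_{-t_0}^{t_0}\frac{\sin\xi t\,\sin t}{\sqrt{\alpha^2-\sin^2t}}\,dt .$$
The analogue of (7) for $V$ is $\tilde Cv+\tilde Su$, where a tilde means that $\alpha$ and $\beta$ are exchanged.

Substitute $\sin t=\alpha\sin\phi$ in $C$, and integrate by parts in $S$. This gives
$$C=\frac1\pi\int_{-\pi/2}^{\pi/2}\cos\xi t\,d\phi,\qquad S=\frac\xi\pi\int_{-t_0}^{t_0}\cos\xi t\,\operatorname{arccosh}\frac{\cos t}\beta\,dt.$$
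Differentiating these formulas yields
$$\partial_\theta C=\frac{\xi\beta}{\alpha}S,\qquad\partial_\theta S=-\frac{\xi\alpha}{\beta}C.\tag{8}$$
At $\xi=0$ we have $C=1$ and $S=\partial_\xi C=0$. Also $\partial_\xi S=-\log\beta$ there, as one sees by integrating (8) from $\theta=\pi/2$.

Suppose that $z$ is holomorphic beyond $D_\sigma$. Taylor expansion and (7), continued analytically in $k$, give
$$U=u+\tfrac{i\varepsilon}2\big(v\log(1-k)\big)'+O(\varepsilon^2),\qquad V=v+\tfrac{i\varepsilon}2\big(u\log k\big)'+O(\varepsilon^2).$$
Since $u\cdot v=0$, $u\cdot u=k\,c\cdot c$ and $v\cdot v=(1-k)\,c\cdot c$, we obtain
$$U\cdot V=-\tfrac{i\varepsilon}4E'+O(\varepsilon^2),\qquad E=-(c\cdot c)\big(k\log k+(1-k)\log(1-k)\big).\tag{9}$$
So one of the six real conditions in (6) degenerates as $\varepsilon\to0$, and its leading term is (1). We will divide that condition by $\varepsilon$.

### 3.3. The period map

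Write $u_0,v_0$ for $u,v$ at $z=0$, and use the components
$$U_1=\frac{U\cdot u_0}{u_0\cdot u_0},\quad U_2=U\cdot v_0,\quad U_3=U\cdot\mathbf e_3,\qquad V_1=V\cdot u_0,\quad V_2=\frac{V\cdot v_0}{v_0\cdot v_0},\quad V_3=V\cdot\mathbf e_3.$$
They are $\pi$-periodic, and $U\cdot V=\sum U_jV_j$. Since $U,V$ satisfy (3), the functions $U_3,V_3$ have imaginary Fourier coefficients and the others have real ones.

Because $m$ is odd, a $\pi$-periodic trigonometric polynomial of degree less than $m$ is uniquely determined by arbitrary values at the $m$ nodes in a period. The same holds for the half-nodes. Let $I$ and $I'$ be the two interpolation operators. Let $\Im f$ denote the holomorphic extension of $\operatorname{Im}f|_{\mathbb R}$. Set
$$\Pi=\sum_jU_j\,I'V_j,\qquad P_m(z)=\Im\big(IU_1,\ IU_2,\ IU_3,\ I'V_2,\ I'V_3,\ \varepsilon^{-1}I\Pi\big).$$

The target $\mathcal T_m$ consists of sextuples of real $\pi$-periodic trigonometric polynomials of degree less than $m$, the third and fifth even and the rest odd. Give it the norm of $(\mathcal H^{5/2})^5\times\mathcal H^{3/2}$.

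The equation $P_m(z)=0$ implies (6). Indeed, $U_1\neq0$, so the last component makes $I'V_1$ real at the nodes, and hence real on all of $\mathbb R$.

Write $dP_m$ for the derivative at $0$.

**Lemma 2.**

(a) *The maps $P_m$ are uniformly $C^2$ on a fixed ball in $\mathcal Z$, and $P_m(0)=O(\varepsilon)$.*

(b) *If $z_m\rightharpoonup0$, then $dP_mz_m\rightharpoonup0$.*

(c) *If $z$ is holomorphic beyond $D_\sigma$, then $dP_mz$ converges in norm to the function given on $\mathbb R$ by*
$$dP_\infty z=\Big(\operatorname{Im}(\lambda-\vartheta\tan\theta),\ \ell^2\alpha\beta\operatorname{Im}\omega,\ \ell\alpha\operatorname{Im}\omega_1,\ \operatorname{Im}(\lambda+\vartheta\cot\theta),\ \ell\beta\operatorname{Im}\omega_2,\ -\tfrac14\operatorname{Re}(\delta E)'\Big),$$
*where $\delta E=2E\lambda+(\partial_\theta E)\vartheta$.*

*Proof.* Let $\|\cdot\|_p^-$ be the norm with $\sigma-2\varepsilon$ in place of $\sigma$. On polynomials of degree less than $m$ it is uniformly equivalent to $\|\cdot\|_p$. For $|t|\le\pi/2$, Fourier series give
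$$\|f(\cdot+\varepsilon t)\|^-_p\le\|f\|_p,\qquad\|f(\cdot+\varepsilon t)-f\|^-_{p-1}\le2\varepsilon\|f\|_p .$$

The $n$th coefficient of $If$ or $I'f$ is $\sum_j\pm f_{n+2mj}$, and $|n+2mj|\ge m|j|>|n|$ for $j\ne0$. Cauchy–Schwarz therefore gives
$$\|If-f\|^-_{p'}+\|I'f-f\|^-_{p'}\le K\varepsilon^{p-p'}\|f\|^-_p\qquad(0\le p'\le p,\ p>\tfrac12).$$

Take $p=2$ or $p=\frac52$, and let $z$ range over a small complex ball in $(\mathcal H^p)^5$, keeping period $\pi$. Then $U,V$ are bounded in $\|\cdot\|_p^-$. Moreover
$$\Pi=(U-u)\cdot V+u\cdot(V-v)+\sum_jU_j(I'V_j-V_j)$$
is $O(\varepsilon)$ in $\|\cdot\|^-_{p-1}$. Thus $P_m$ is $\Im$ of a uniformly bounded holomorphic map into $(\mathcal H^p)^5\times\mathcal H^{p-1}$.

Cauchy's estimates with $p=\frac52$ give the $C^2$ bound. The case $p=2$ and compactness of the embedding give (b). For data holomorphic beyond $D_\sigma$, the interpolation errors are exponentially small. So (9) gives (c), and (9) together with (1) gives $P_m(0)=O(\varepsilon)$. ∎

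The normal displacements of the four wings will be governed by
$$\begin{aligned}h_A^\pm&=n_A\cdot(\delta c\mp i\,\delta a)=\ell\big[\beta\omega_1-\alpha\omega_2\mp i(\omega+\vartheta)\big],\\ h_B^\pm&=n_B\cdot(\delta c\mp i\,\delta b)=\ell\big[-\beta\omega_1-\alpha\omega_2\mp i(\omega-\vartheta)\big].\end{aligned}\tag{10}$$
The next lemma is the key step. It says that high-frequency period errors can be corrected with negligible normal displacement of the wings.

**Lemma 3.** *Let $\tau_m\in\mathcal T_m$ with $\tau_m\rightharpoonup0$. There are $z_m\rightharpoonup0$ in $\mathcal Z$ such that $\|dP_mz_m-\tau_m\|\to0$. Moreover, $h_A^\pm(z_m)\to0$ uniformly on $0\le y\le2\sigma$, and $h_B^\pm(z_m)\to0$ uniformly on $-2\sigma\le y\le0$.*

*Proof.* First freeze the coefficients. For $0<n<m$ put $\xi=\varepsilon n$ and $\xi'=1-\xi$. Consider the variations
$$(\lambda,\ \vartheta,\ \pm\vartheta,\ i\alpha\mu,\ \mp i\beta\mu)\,e^{\pm inw},\qquad\lambda,\vartheta,\mu\in\mathbb R.\tag{11}$$
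With the upper sign both functions $h_B$ vanish. With the lower sign both functions $h_A$ vanish. By (7) and (8), omitting the factor $\ell e^{\pm inw}$,
$$\begin{aligned}\mathbf e_1\cdot\delta U&=\alpha C\lambda-\beta(C+\xi'S)\vartheta,&\mathbf e_2\cdot\delta V&=\beta\tilde C\lambda+\alpha(\tilde C+\xi'\tilde S)\vartheta,\\ \pm\mathbf e_2\cdot\delta U&=\beta S\lambda+\alpha(S+\xi'C)\vartheta,&\pm\mathbf e_1\cdot\delta V&=\alpha\tilde S\lambda-\beta(\tilde S+\xi'\tilde C)\vartheta,\\ \mathbf e_3\cdot\delta U&=i(\alpha^2C-\beta^2S)\mu,&\pm\mathbf e_3\cdot\delta V&=-i(\beta^2\tilde C-\alpha^2\tilde S)\mu .\end{aligned}$$

Add the two variations (11), with parameters $(\lambda^\pm,\vartheta^\pm,\mu^\pm)$, and take imaginary parts on $\mathbb R$. The system splits into three blocks, one for each line. Note that $C,\tilde C,S,\tilde S>0$ for $0<\xi\le1$.

- The first line acts on $(\lambda^+-\lambda^-,\vartheta^+-\vartheta^-)$. Its determinant is $\alpha^2C(\tilde C+\xi'\tilde S)+\beta^2\tilde C(C+\xi'S)$, which is positive on $[0,1]$.
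- The second line acts on $(\lambda^++\lambda^-,\vartheta^++\vartheta^-)$. Its determinant is $-\beta^2S(\tilde S+\xi'\tilde C)-\alpha^2\tilde S(S+\xi'C)$. This is negative on $(0,1]$. It has a simple zero at $\xi=0$, with derivative $\alpha^2\log\alpha+\beta^2\log\beta<0$.
- The third line acts diagonally on $\mu^+\pm\mu^-$. We have $\alpha^2C-\beta^2S>0$ on $[0,1]$, because $\alpha^2\cos\xi t\cos t-\beta^2\sin\xi t\sin t\ge\alpha^2-\sin^2t$. Likewise $\beta^2\tilde C-\alpha^2\tilde S>0$.

The row $\delta U_2+\delta V_1$ vanishes at $\xi=0$. Let $\mathbf M(s,\xi)$ be the matrix sending the six parameters to the sine or cosine coefficients of
$$\operatorname{Im}\big(\delta U_1,\ \delta U_2,\ \delta U_3,\ \delta V_2,\ \delta V_3,\ \xi^{-1}(\delta U_2+\delta V_1)\big).$$
We have shown that $\mathbf M$ is analytic and invertible for all real $s$ and all $\xi\in[0,1]$. We take $\sigma$ small enough that $\mathbf M^{-1}$ is bounded and holomorphic in $w$ near $D_{2\sigma}$.

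Let $\hat\tau_n$ be the vector of $n$th coefficients of $\tau_m$, with the sixth entry divided by $n$. The corresponding series $\hat\tau$ is weakly null in $\mathcal H^{5/2}$, so $\|\hat\tau\|_{3/2}\to0$. The constant terms of $\tau_m$ tend to zero and can be ignored. Let $z_m$ be the sum, over even $0<n<m$, of the variations (11) with parameters $\mathbf M(w,\varepsilon n)^{-1}\hat\tau_n$.

We use the following bound. If the functions $B_n$ are holomorphic and bounded by $1$ on $D_{2\sigma}$, then
$$\Big\|\sum B_n(w)x_ne^{inw}\Big\|_p\le K\Big\|\sum x_ne^{inw}\Big\|_p.\tag{12}$$
This holds because the $j$th Fourier coefficient of $B_n$ is at most $e^{-2\sigma|j|}$.

By (12), $z_m$ is bounded in $\mathcal Z$ and $\|z_m\|_{3/2}\to0$. Replacing $w+\varepsilon t$ by $w$ in the coefficients of the period integrals changes the $n$th term by $O(\varepsilon|\hat\tau_n|)e^{\pm inw}$ on $D_{2\sigma}$. So (12) shows that the first five components of $dP_mz_m-\tau_m$ are $O(\varepsilon)$. It also gives, in $\mathcal H^{3/2}$,
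$$\Im\,\delta U_2=\tau_{m,2}+o(\varepsilon),\qquad\Im\,\delta V_1=\varepsilon\tau_{m,6}-\tau_{m,2}+o(\varepsilon).$$

At $z=0$ we have $(U_j;I'V_j)=(1,0,0;0,1,0)+O(\varepsilon)$. Hence
$$\delta\Pi=\delta U_2+I'\delta V_1+O(\varepsilon\|z_m\|_{3/2})$$
in the norm $\|\cdot\|_{3/2}^-$. Since $I$ and $I'$ fix the components of $\tau_m$, the sixth component of $dP_mz_m-\tau_m$ also tends to zero.

Finally, $h_A^\pm(z_m)=\sum_{n>0}O(|\hat\tau_n|)e^{inw}$ and $h_B^\pm(z_m)=\sum_{n>0}O(|\hat\tau_n|)e^{-inw}$. Since $\sum|\hat\tau_n|\to0$, the last assertion follows. ∎

### 3.4. Matching with the rest of the surface

The *collars* are the four annuli $\sigma/2\le|y|\le\sigma$ in $A$ and $B$. Parametrize them by $A(w),A(\bar w)$ for $y>0$, and by $B(w),B(\bar w)$ for $y<0$.

Continue $\nu$ along the imaginary axis from $\zeta(0)=\sqrt{k(0)}$. This branch satisfies
$$\nu=a+O(e^{-2my})\quad(y\ge\varepsilon),\qquad\nu=b+O(e^{-2m|y|})\quad(y\le-\varepsilon).\tag{13}$$

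On each collar the form $\operatorname{Re}[(c\mp i\nu)\,dw]$ is equivariant. Its period is fixed by $Q$ and reversed by $R$, so it vanishes, even when (6) fails. The form therefore has an equivariant primitive, unique up to vertical translation.

For $\kappa\in\mathbb R$, let $W_m(z,\kappa)$ be the equivariant primitive whose height is $\kappa$ plus the height of
$$\gamma(0)+\operatorname{Re}\int_0^wc\,dw\pm\operatorname{Im}\int_{w_0}^w\nu\,dw .$$
Here $w_0$ is the first branch point to the right of $0$, and the path runs to $0$ and then along the imaginary axis to the collar. The map $W_m$ is a minimal immersion of the collars. When (6) holds, it extends over $\Sigma$ by (4).

Define $W_\infty$ in the same way, with $a$ or $b$ in place of $\nu$ and $0$ in place of $w_0$. Then $W_\infty(0,0)=X$. By (13) and Cauchy's estimates, $W_m-W_\infty=O(\varepsilon)$ in $H^4$, together with two derivatives in $(z,\kappa)$.

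Choose $\Lambda$ normal on $A(D_{2\sigma})$ and $B(D_{2\sigma})$. Let $\mathcal X_0\subset\mathcal X$ and $\mathcal Y_0\subset\mathcal Y$ consist of the sections vanishing on $A(D_\sigma)$ and $B(D_\sigma)$. Fix a bounded equivariant operator $\mathbf E$ extending $H^4$ vector fields outward from the collars, with support in $|y|<2\sigma$. Define
$$\mathcal F_m(z,\kappa,\psi)=\Big(P_m(z),\ \mathbf H\big(\mathbf E(W_m(z,\kappa)-X)+\psi\big)\Big).$$
The second component is computed outside the annuli $|y|<\sigma/2$. It vanishes on the collars, and we extend it by zero.

Thus $\mathcal F_m$ maps a fixed ball of $\mathcal Z\times\mathbb R\times\mathcal X_0$ to $\mathcal T_m\times\mathcal Y_0$. It is uniformly $C^2$, and $\mathcal F_m(0)=O(\varepsilon)$. Its zeros give glued minimal surfaces.

**Lemma 4.** *For large $m$, the operators $d\mathcal F_m(0)$ have uniformly bounded right inverses.*

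*Proof.* We may replace $W_m$ by $W_\infty$. Write $\delta W=dW_\infty(z,\kappa)$.

If the lemma fails, then along a subsequence there are unit vectors $(\tau_m,f_m)$ whose images under the adjoints tend to zero. For a contradiction it suffices to find a bounded sequence whose images lie within $\frac12$ of $(\tau_m,f_m)$. Pass to a weakly convergent subsequence and truncate the Fourier series of the limit of $\tau_m$. It is then enough to treat two cases: a weakly null sequence, and a fixed pair $(\tau,f)$ with $\tau$ a trigonometric polynomial.

Both cases use the following observation.

(∗) Suppose that $L\eta=f\in\mathcal Y_0$ and that $(\delta W)^\perp=\eta+\eta'$ on the collars. Then $\psi=\eta-(\mathbf E(\delta W-\eta'))^\perp$ vanishes on the collars and extends by zero to an element of $\mathcal X_0$. The second component of $d\mathcal F_m(z,\kappa,\psi)$ equals $f+L\mathbf E\eta'$.

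*Case 1: $(\tau_m,f_m)\rightharpoonup0$.* Let $\partial^{-1}$ integrate a Fourier series after discarding its constant term. We claim that for $z_m\rightharpoonup0$ and $\kappa=0$,
$$N\cdot\delta W=\operatorname{Re}\,\partial^{-1}h+o(1)\quad\text{in }H^4\text{ on each collar}.\tag{14}$$
Here $N$ is the unit normal and $h$ is the corresponding function in (10).

Let $\Phi$ be the unperturbed null vector $c\mp ia$ or $c\mp ib$, and let $n$ be $n_A$ or $n_B$ accordingly. Since $\Phi\cdot\delta\Phi=0$, we can write $\delta\Phi=h_0\Phi+hn$. Integration by parts and compactness give
$$\delta W=\operatorname{Re}\big[(\partial^{-1}h_0)\Phi+(\partial^{-1}h)n\big]+o(1).$$
Now $N\cdot\Phi=0$. Also $n\in\operatorname{span}(N,\Phi)$ and $n\cdot n=1$, so $N\cdot n=1$ by continuity from the real axis. This proves (14).

Use a bounded right inverse of $L$ to solve $L\eta_m=f_m$, with $\eta_m\rightharpoonup0$. On $A(D_\sigma)$, $\eta_m$ is a Jacobi field, so $\Delta\eta_m\to0$ in $H^2$. Solving a Dirichlet problem shows that $\eta_m$ is harmonic up to an error $o(1)$ in $H^4$. Thus $\eta_m=\operatorname{Re}F_A+o(1)$, where $F_A\rightharpoonup0$ in $\mathcal H^{7/2}$ is $\pi$-periodic with real Fourier coefficients. Define $F_B$ likewise.

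By (10) there is $z_m^1\rightharpoonup0$ in $\mathcal Z$ with $\lambda=0$ and
$$h_A^\pm=\tfrac d{dw}\big[F_A(\pm w)\big],\qquad h_B^\pm=\tfrac d{dw}\big[F_B(\pm w)\big].$$
Since $\operatorname{Re}F(-w)=\operatorname{Re}F(\bar w)$ for these functions, (14) gives $(\delta W)^\perp=\eta_m+o(1)$ on all four collars.

By Lemma 2(b), $\tau_m-dP_mz^1_m\rightharpoonup0$. Lemma 3 provides a correction $z_m^2$ for this error. By (14), its normal displacement is $o(1)$. Apply (∗) to $z_m^1+z_m^2$.

*Case 2: a fixed pair.* We can solve $dP_\infty z=\tau$ with $z$ holomorphic beyond $D_\sigma$. The first five equations determine $\operatorname{Im}z$ on $\mathbb R$. The sixth is solved by choosing $\operatorname{Re}\lambda$, since $\tau_6$ is odd and so has mean zero. By Lemma 2(c), subtracting this solution reduces us to $\tau=0$.

By density, we may assume that $f$ vanishes on the annuli $|y|\le\sigma_1$ for some $\sigma_1\in(\sigma,2\sigma)$. Solve $L\eta=f$. On $A(D_{\sigma_1})$ regard $\eta$ as a scalar and put $Y_A=\eta N+\phi A_w+\bar\phi A_{\bar w}$, where $\phi$ solves the $\bar\partial$-equation
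$$|A_w|^2\,\partial_w\bar\phi=-\eta\,N_w\cdot A_w .$$
This equation says that $Y_A$ is infinitesimally conformal. Since $\eta$ is a Jacobi field there, $Y_A$ is harmonic. Average it over $G$, and construct $Y_B$ likewise.

We may add $\operatorname{Re}[\phi_1(c-ia)]$ to $Y_A$ for any holomorphic $\phi_1$ respecting the symmetry. Along $\gamma$ this adds $(\operatorname{Re}\phi_1)c+(\operatorname{Im}\phi_1)a$. The same holds for $Y_B$ with $b$ in place of $a$. Since $c,a,b$ form a basis, we can arrange that $Y_A=Y_B$ on $\gamma$.

The Cauchy data $\delta c=\partial_sY_A$, $\delta a=\partial_yY_A$ and $\delta b=\partial_yY_B$ then satisfy the linearization of (2). So they come from some $z\in\mathcal Z$ that is real on $\mathbb R$ and holomorphic beyond $D_\sigma$.

A further common reparametrization, with $\phi_1$ real on $\mathbb R$, changes $\delta E$ by $2E\phi_1'$. Use it to make $\delta E$ constant. Now $dP_\infty z=0$, and for a suitable $\kappa$ we have $(\delta W)^\perp=\eta$ on the collars. Apply (∗) and Lemma 2(c). ∎

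By Lemma 4 and the contraction principle, $\mathcal F_m$ has a zero of size $O(\varepsilon)$ at which its derivative is onto. Let $M^m$ be the resulting $G$-surface. It is smooth by elliptic regularity.

### 3.5. Properties of the glued surface

**Convergence and embeddedness.** Since $z=O(\varepsilon)$, dilations of $\Sigma$ by $m$ around convergent sequences of nodes converge smoothly on bounded $t$-sets to Scherk towers (5). For $|y|\ge\varepsilon$, (13) shows that the differential of (4) differs by $O(\varepsilon+e^{-2m|y|})$ from that of the corresponding half of $A$ or $B$. Hence (4) is within $O(\varepsilon)$ of these half-annuli. Together with the outer estimates, this proves assertion 2.

Suppose that two distinct points of $\Sigma$, over $w$ and $w'$, have the same image for arbitrarily large $m$. Transversality of $A$ and $B$ gives $|w-w'|=O(\varepsilon)$. Along a subsequence, one of the following occurs.

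- The quantity $m|y|$ stays bounded. This contradicts smooth convergence to the injective immersion (5).
- We have $m|y|\to\infty$, and then both points lie on the same sheet. On a disc containing $w$ and $w'$, the differential converges uniformly to a constant injective map. This is again a contradiction.

So $\Sigma$ is embedded. On the collars and beyond, $M^m$ is a small perturbation of $M$. Stability of the intersection pattern gives assertion 1.

**Nondegeneracy.** Let $f\in\mathcal Y_0$. Since $\mathcal F_m$ is a submersion at our zero, there is a curve through that zero along which $\mathcal F_m=(0,tf)$. It gives a family of immersed surfaces, each minimal on its inner part. Differentiating at $t=0$ shows that the range of the operator $L$ of $M^m$ contains every source vanishing on $\Sigma$.

For a general source, first solve the Jacobi equation on a slightly larger invariant compact domain whose Dirichlet spectrum avoids $0$. Cut this solution off outside $\Sigma$. The remaining source vanishes on $\Sigma$, so $L$ is onto.

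**Traces.** Consider the cells of $\Sigma$ over the rectangles $|s-s_0|\le\pi\varepsilon/2$, $|y|\le\varepsilon$, where $s_0$ is a node. After dilation they are uniformly close to a compact family of connected pieces of Scherk towers. So they satisfy uniform Poincaré and trace inequalities.

Let $F^i(s,|y|)$, $1\le i\le4$, be the values of a function $F$ on the four wings. Summing over the cells gives $\int|F^i(s,\varepsilon)-F^j(s,\varepsilon)|^2ds\le K\varepsilon\,\mathcal E(F)$. Integrating along the wings and using conformal invariance of the energy, we get
$$\int_0^{2\pi}|F^i(s,d)-F^j(s,d)|^2\,ds\le Kd\,\mathcal E(F)\qquad(\varepsilon\le d\le\sigma).$$
Let $m\to\infty$ and then $d\to0$. This proves assertion 3 and completes the proof of Theorem C. ∎

## 4. Proof of Theorems A and B

From now on $a$ denotes a neck radius. Let $\mathcal C(a,H)$ be the catenoid $r=a\cosh s$, $x_3=H+as$. Let $s_*\approx1.1997$ solve $s\tanh s=1$. Call a catenoid component of a configuration *clean* if its circles $s=\pm s_*$ and $s=1$ contain no multiple points.

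### 4.1. Three operations

Each of the following operations turns a configuration into a configuration.

**Resolving.** Apply Theorem C to a seam.

**Adding.** Add $\mathcal C(a,H)$ in one of two ways.

(a) Fix $a$ so that $\pm a$ are not growths of existing ends, and take $H$ large. All new intersections occur at large $\rho$. Along each meridian, the height difference between an old end of growth $\mu$ and an end of the new catenoid has $\rho$-derivative tending to $\mu\mp a\ne0$. So each such pair of ends meets in one seam or not at all. The new catenoid meets exactly the old ends with $\mu>-a$.

(b) Take $H=0$ and $a$ large. The old ends have height $O(\log r)$ and slope $O(1/r)$. Intersections therefore have $|x_3|=O(\log a)$, where the new catenoid is almost vertical. It meets each old end in exactly one seam.

In both cases the new catenoid is clean and avoids any prescribed compact set. There are no triple points, because the old ends are disjoint far out. Nondegeneracy follows from Lemma 1.

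**Splitting.** Replace a clean catenoid $\mathcal C(a,H)$ by a *cluster* of $N$ catenoids $\mathcal C(a_i,H)$, with distinct $a_i$ close to $a$. The number $N$ is arbitrary.

Two members of the cluster meet transversally in exactly two circles. By Rolle's theorem in the variable $a$, these circles are close to $s=\pm s_*$. No three members have a common point, because $a\mapsto a\cosh(x/a)$ is strictly convex for $x\ne0$ and injective for $x=0$. Intersections with the other components are stable and stay away from these circles.

### 4.2. An energy estimate

We will add catenoids $\mathcal C_1,\mathcal C_2,\dots$ in turn. When $\mathcal C_n$ is added, choose a continuous rotationally symmetric function $\chi_n:\mathbb R^3\to[0,1]$ equal to $1$ on its circle $s=1$. Take the support so small that it meets the configuration only in the band $|s-1|<\frac1{10}$ of $\mathcal C_n$. In all later operations we keep seams and new catenoids away from this support. Put
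$$\langle F\rangle_n=\frac{\int F\chi_n\,dA}{\int\chi_n\,dA}.$$

A *test function* on a configuration is a function $F\in H^1_{\rm loc}$ with $0\le F\le1$ and $\mathcal E(F)\le1$, whose traces on the two sheets agree along every seam. Consider the condition
$$\sup_{F\text{ test}}\big|\langle F\rangle_n-\langle F\rangle_{n+1}\big|<2^{-n}.\tag{$I_n$}$$

**Lemma 5.** *Resolving a seam with $m$ large preserves $(I_n)$.*

*Proof.* By assertions 2 and 3 of Theorem C, any sequence of test functions on the surfaces $M^m$ has a subsequence converging weakly to a test function on $M$. The averages converge. So the upper limit of the suprema on $M^m$ is at most the supremum on $M$. ∎

**Lemma 6.** *Suppose that $\mathcal C_n$ and $\mathcal C_{n+1}$ meet in a circle with $|s|<T_n$ on both, where $T_n\ge2$. If each is split into at least $N\ge9\cdot4^nT_n$ sufficiently close copies, then $(I_n)$ holds on the union of the two clusters.*

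*Proof.* Let $\mathcal E_i$ be the energy of $F$ on copy $i$. The coordinates $(s,\varphi)$ are conformal. By Cauchy–Schwarz, the angular mean of $F$ on this copy varies by at most $(T_n\mathcal E_i/\pi)^{1/2}$ over $|s|\le T_n$.

Each copy $i$ in the first cluster meets each copy $j$ in the second along a circle in this range, and their angular means agree there. So the $\chi$-weighted averages of $F$ on these two copies differ by at most $(T_n/\pi)^{1/2}(\mathcal E_i^{1/2}+\mathcal E_j^{1/2})$.

In a cluster of $N'$ sufficiently close copies, each copy has weight at most $2/N'$ in $\langle F\rangle$. Also $\sum_i\mathcal E_i^{1/2}\le\sqrt{N'}$. Averaging over $i$ and $j$ gives
$$|\langle F\rangle_n-\langle F\rangle_{n+1}|\le4\sqrt{T_n/(\pi N)}<2^{-n}.\qquad∎$$

### 4.3. The induction

Start with a configuration $M_1$ made of concentric catenoids, possibly empty. Add $\mathcal C_1$ and $\mathcal C_2$, and split $\mathcal C_1$ into a cluster $\mathcal K_1$ as required by Lemma 6. In either mode of adding, consecutive catenoids meet, so the numbers $T_n$ are defined.

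At stage $n$ we have a configuration $M_n\sqcup\mathcal K_n\sqcup\mathcal C_{n+1}$. The catenoid $\mathcal C_{n+1}$ is clean, and $(I_j)$ holds on $M_n\sqcup\mathcal K_n$ for all $j<n$. Proceed as follows.

1. Add $\mathcal C_{n+2}$ outside $\overline B_{n+2}$, so far away that $\mathcal C_{n+1}$ stays clean.
2. Split $\mathcal C_{n+1}$ into a cluster $\mathcal K_{n+1}$ of at least $9\cdot4^{n+1}\max(T_n,T_{n+1})$ close copies. By Lemma 6, $(I_j)$ now holds on $M_n\sqcup\mathcal K_n\sqcup\mathcal K_{n+1}$ for all $j\le n$.
3. Resolve the finitely many seams of $M_n\sqcup\mathcal K_n$ one at a time. By Lemma 5 we can preserve these inequalities. Call the resulting embedded surface $M_{n+1}$.

For large $n$, the seams resolved at stage $n$ lie outside $\overline B_n$. So $M_{n+1}$ can be made as close as we like to $M_n$ in $C^n$ on that ball. Embeddedness of a compact piece is an open condition. If the errors decrease fast enough, $M_n$ therefore converges smoothly, with multiplicity one, to a properly embedded minimal surface $M$.

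We also make the perturbations of each end summable. An end that meets no later catenoid then converges to a catenoidal end of $M$.

**Topology.** Form a locally finite graph in which each catenoid of $M_1$ and of the clusters is a line, and each seam is a vertex joining two lines. The surface $M$ is a union of compact connected pieces indexed by the vertices and annuli indexed by the edges. So it has the same components and ends as the graph.

Any two lines meet, so $M$ is connected. After a finite subgraph is removed, the untouched lines still lie in one component. Every half-line with infinitely many vertices meets that component. Hence $M$ has one catenoidal end for each end that is crossed only finitely often, and exactly one further end.

**Transience.** Suppose that $M$ is recurrent. Then compact sets have zero capacity [G]. So there is $F\in C_c^\infty(M)$ with $0\le F\le1$ and $\mathcal E(F)<1$, equal to $1$ on $M\cap\operatorname{supp}\chi_1$.

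Extend $F$ to a compactly supported smooth function $\mathbb R^3\to[0,1]$. For all large $n$ it restricts to a test function on $M_n\sqcup\mathcal K_n$. Passing to the limit gives $|\langle F\rangle_j-\langle F\rangle_{j+1}|\le2^{-j}$ on $M$ for every $j$. But $\langle F\rangle_1=1$, while $\langle F\rangle_n=0$ for large $n$. This gives $1\le\sum_{j<n}2^{-j}<1$, a contradiction. So $M$ is transient.

### 4.4. Proof of Theorem A

Add catenoids by method (a).

For finite $q$, let $M_1$ consist of $q-1$ concentric catenoids with distinct radii in $(2,3)$. Choose each new radius in $(1,2)$, larger than all absolute growths already in that interval. Keep all perturbations small enough that each absolute growth stays in its open interval. The $q-1$ lower ends of $M_1$ then meet no later catenoid, while every other end meets all later ones. So $M$ has $q$ ends.

For $q=\infty$, take $M_1$ empty and choose each new radius smaller than all existing absolute growths. A new catenoid meets the existing upper ends and none of the existing lower ends. So $M$ has infinitely many catenoidal ends and one further end, which is a limit end.

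In either case, $M$ is transient and has a catenoidal end. That end is conformally a punctured disc. Fill in the puncture $p$. The Riemann surface $M\cup\{p\}$ is still transient, since points have zero capacity. It therefore has a Green's function with pole at $p$. The restriction of this function to $M$ is positive, harmonic and nonconstant. ∎

### 4.5. Proof of Theorem B

Take $M_1$ empty and add catenoids $\mathcal C_n=\mathcal C(a_n,0)$ by method (b), with $a_n$ increasing to infinity. Every end is crossed infinitely often, so $M$ has one end. It is transient by §4.3.

On each catenoid,
$$\frac{|x_3|}r\le\max_s\frac{s}{\cosh s}=0.6627\ldots<\frac23 .$$
The condition $\sup|x_3|/r<\frac23$ is preserved when a seam is resolved with $m$ large, by assertion 2 of Theorem C. So $M\subset\{|x_3|\le\frac23r\}$.

Take $\chi_n$ supported in $B_{3a_n}$. The size of $\mathcal K_n$ is chosen after $a_{n+1}$, so we can also require that
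$$\int_{\mathcal K_n}\chi_n\,dA>\Psi(3a_{n+1}).$$
We preserve this strict lower bound for $\int\chi_n\,dA$ at every later step. For $3a_n\le R\le3a_{n+1}$ we then have
$$\operatorname{Area}(M\cap B_R)\ge\int_M\chi_n\,dA\ge\Psi(3a_{n+1})\ge\Psi(R).\qquad∎$$

This surface meets the double cone $\{|x_3|=r\}$ in at most one point. Taking $\Psi(R)=e^R$ therefore disproves Conjecture 3 and answers [CMM, Question 3.1] affirmatively.
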